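\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[bbgreekl]{mathbbol}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}

\newtheorem{lem}{Lemma}
\newtheorem*{thm*}{Theorem}

\newcommand{\Prism}{\mathbbl{\Delta}}
\newcommand{\HT}{\overline{\Prism}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\Tot}{\mathrm{Tot}\,}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\syn}{\mathrm{syn}}
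\newcommand{\Det}{\mathrm{det}}
\newcommand{\tate}{\langle t\rangle}

\begin{document}

\title{Milne's correcting factor, $F$-gauges and local Tamagawa numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morin rewrote Milne's formula for zeta values over a finite field as an identity in a fundamental line involving derived de Rham cohomology. We prove the $p$-adic form of this identity, unconditionally, for every perfect prismatic $F$-gauge on a proper local complete intersection over $\Z_p$. We deduce Conjecture $C_{EP}$ of Fontaine and Perrin-Riou for all crystalline representations of all $p$-adic fields.
\end{abstract}

\maketitle

Milne's formula \cite{Milne} for the leading coefficient $\zeta^*(X,n)$ of the zeta function of a smooth projective variety $X/\F_q$ contains a power of $q$ made from Hodge numbers, the correcting factor. Morin \cite{Morin} proved that this factor is the Euler characteristic of $R\Gamma(X,L\Omega^*_{X/\Z}/F^n)$. When the Weil-\'etale cohomology groups are finitely generated, he deduced that
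\begin{equation}\label{morin}
\Det_{\Z}R\Gamma_W(X,\Z(n))\otimes\Det_{\Z}R\Gamma(X,L\Omega^*_{X/\Z}/F^n)=\lambda\big(\zeta^*(X,n)^{-1}\big)\cdot\Z
\end{equation}
for a natural trivialization $\lambda$. His purpose was to put the formula in a shape that could extend to schemes over $\Z$, and eventually to motives. The de Rham complex affects only the $p$-part of (\ref{morin}), where $p$ is the characteristic. In this note we extend that part to mixed characteristic and to arbitrary coefficients. The role of motives is played by the $F$-gauges of Drinfeld and Bhatt--Lurie \cite{Bhatt}.

Over a finite field, the formula has been extended to singular and open varieties under resolution of singularities \cite{MorinII}, freed from the semisimplicity hypothesis \cite{Hyslop}, and proved for general $p$-adic coefficients on $\mathrm{Spec}(\F_q)$ (see \cite{MR} and \cite{Mondal}). In mixed characteristic, the closest work is that of Flach, Krause and Morin \cite{FKM}. For the coefficients $\Z_p(n)$, and for $X$ proper with perfect cotangent complex, they compute the determinant of the syntomic cohomology of $X$ relative to $X/p$. They deduce the local factors of the conjecture of \cite{FM} for smooth projective schemes over number rings. They also deduce Conjecture $C_{EP}(V)$ of Fontaine and Perrin-Riou (\cite{FPR}, \cite{PR} C.2.9) for $V=\Q_p(n)$ over any $p$-adic field $K$. For general crystalline $V$, this conjecture was proved by Benois and Berger \cite{BB} when $K/\Q_p$ is unramified, and after cyclotomic base change from that case. To our knowledge it has remained open for general $K$.

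Let $X$ be a proper scheme over $\Z_p$ which is a local complete intersection over $\Z_p$. It need not be flat, so smooth proper varieties over $\F_q$ are allowed, as are all regular proper schemes. Let $E$ be a perfect $F$-gauge on the $p$-adic completion of $X$. It has a syntomic complex $R\Gamma_{\syn}(X,E)$, a de Rham complex $R\Gamma_{\dR}(X,E)$ with Hodge filtration $F^\bullet$, and an $L$-function
$$L(X,E,t)=\prod_{x}\prod_i\Det\big(1-t^{\deg x}\varphi^{\deg x}\mid H^i(E_x)[1/p]\big)^{(-1)^{i+1}}.$$
Here $x$ runs over the closed points, degrees are taken over $\F_p$, and $E_x$ is the fibre of $E$ over $W(k(x))$. For the Breuil--Kisin twist $E=\cO\{n\}$ one has
\begin{gather*}
R\Gamma_{\syn}(X,E)=R\Gamma(X,\Z_p(n)),\qquad R\Gamma_{\dR}(X,E)/F^0=R\Gamma(X,L\Omega^*_{X/\Z_p}/F^n),\\
L(X,E,t)=Z(X_{\F_p},p^{-n}t).
\end{gather*}
We define the fundamental line and the Gamma factor by
\begin{gather*}
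\Delta(X,E):=\Det_{\Z_p}R\Gamma_{\syn}(X,E)\otimes\Det_{\Z_p}\big(R\Gamma_{\dR}(X,E)/F^0\big),\\
\Gamma(X,E):=\prod_{m<0}(-m-1)!^{\,h_m},\qquad h_m:=\sum_i(-1)^i\,\mathrm{rank}_{\Z_p}H^i\big(\gr_F^mR\Gamma_{\dR}(X,E)\big).
\end{gather*}
Write $C_{\Q}=C[1/p]$. We shall construct an exact triangle
\begin{equation}\label{triangle}
\big(R\Gamma_{\dR}(X,E)/F^0\big)_{\Q}[-1]\longrightarrow R\Gamma_{\syn}(X,E)_{\Q}\longrightarrow\fib(1-\varphi\mid H),
\end{equation}
where $H$ is the rigid cohomology complex of the special fibre with coefficients in $E$. Decompose $H=H'\oplus H''$ so that $1-\varphi$ is nilpotent on $H'$ and invertible on $H''$. We trivialize the determinant of $\fib(1-\varphi\mid H')$ by the identity of $H'$, and that of $\fib(1-\varphi\mid H'')$ by acyclicity. Then (\ref{triangle}) gives
$$\lambda:\Q_p\stackrel{\sim}{\longrightarrow}\Delta(X,E)_{\Q}.$$
Let $L^*(X,E)$ be the leading coefficient of $L(X,E,t)$ in powers of $1-t$.

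When $X$ is the spectrum of a ring of integers, the formula will have a purely Galois-theoretic consequence. Let $K/\Q_p$ be finite, with discriminant $d_K$ and completed algebraic closure $C$. Let $V$ be a crystalline $\Q_p$-representation of $G_K$ of dimension $r$, and $T\subset V$ a stable lattice. Put $r_j=\dim_K\gr^jD_{\dR}(V)$, $w=\sum jr_j$ and $V^*=V^\vee(1)$. Let $\mathbf t\in B_{\dR}$ be Fontaine's period. Choose an $\cO_K$-lattice $M_T\subset D_{\dR}(V)$ such that the comparison isomorphism induces
\begin{equation}\label{lattice}
\Det_{\cO_K}M_T\otimes_{\cO_K}\cO_C=\Det_{\Z_p}T\otimes\cO_C\,\mathbf t^{w}\quad\text{in }\Det\,V\otimes\gr^wB_{\dR}.
\end{equation}
Let $C_f(V)=[D_{\cris}(V)\to D_{\cris}(V)\oplus D_{\dR}(V)/F^0]$ be the Bloch--Kato complex, in degrees $0$ and $1$. By \cite{BK} \S3 there is an exact triangle $C_f(V)\to R\Gamma(K,V)\to C_f(V^*)^\vee[-2]$. The trace form identifies $(D_{\dR}(V^*)/F^0)^\vee$ with $F^0D_{\dR}(V)$. Cancelling the copies of $D_{\cris}$ by the identity, we get
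$$\delta:\Q_p\stackrel{\sim}{\longrightarrow}\Det_{\Q_p}R\Gamma(K,V)\otimes\Det_{\Q_p}D_{\dR}(V).$$
As usual, $\Gamma^*(i)=(i-1)!$ for $i>0$ and $\Gamma^*(i)=(-1)^i/(-i)!$ for $i\leq0$.

\begin{thm*}
Let $X$ be a proper local complete intersection over $\Z_p$ and let $E$ be a perfect $F$-gauge on $X$. Then $R\Gamma_{\syn}(X,E)$ and $R\Gamma_{\dR}(X,E)/F^0$ are perfect over $\Z_p$, there is an exact triangle (\ref{triangle}), and
$$\Delta(X,E)=\lambda\big(L^*(X,E)^{-1}\cdot\Gamma(X,E)^{-1}\big)\cdot\Z_p.$$
Moreover, for every finite extension $K/\Q_p$ and every lattice $T$ in a crystalline representation $V$ of $G_K$,
$$\Det_{\Z_p}R\Gamma(K,T)\otimes\Det_{\Z_p}M_T=\delta\Big(d_K^{\,r+w}\cdot\prod_j\Gamma^*(-j)^{-[K:\Q_p]\,r_j}\Big)\cdot\Z_p.$$
That is, Conjecture $C_{EP}(V)$ holds.
\end{thm*}

Under Morin's hypotheses, take $E=\cO\{n\}$. Then $\Gamma(X,E)=1$, Frobenius acts trivially on the cohomology of $H'$, and $\lambda$ is given by cup product with a generator of $H^1(\F_p,\Z_p)$. So the first assertion contains the $p$-part of (\ref{morin}).

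In the usual statement of $C_{EP}(V)$, the place of $d_K^{r+w}$ is taken by an $\varepsilon$-factor and a period of $\mathrm{Ind}_K^{\Q_p}V$. Since the Weil--Deligne representation of $V$ is unramified, these contribute $d_K^{r/2+w}$ and $d_K^{r/2}$ respectively, up to units. For $V=\Q_p(n)$ we recover the formula of \cite{FKM}. The Theorem is local at $p$. We prove neither the global conjecture of \cite{FM} nor $C_{EP}(V)$ for general de Rham $V$.

The idea of the proof is to replace $\varphi$ by $t\varphi$, with $t$ in the closed unit disc. The index to be computed becomes a unit of the Tate algebra $\Q_p\tate$, so it has the same absolute value at $t=1$ and at $t=0$. At $t=0$ Frobenius has disappeared, and what is left is a computation with coherent sheaves in the style of \cite{Morin}. To pass to Galois cohomology we prove a duality theorem for $F$-gauges over a ramified ring of integers.

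Several ingredients have precedents. For $E=\cO\{n\}$, the complex at $t=0$ and its factorials appear in \cite{MorinTHH} and \cite{FKM}. The case $t=1$ of Lemma \ref{FMlem} is a form of the Beilinson fibre square, proved in \cite{AMMN} and \cite{FKM} for $\cO\{n\}$, and in \cite{Hauck} for $X$ smooth and proper over $\Z_p$. Lemma \ref{rigid} rests on Dwork's trick. D\'evissage along $v_1$ comes from \cite{Bhatt} and \cite{BM}, and Lemma \ref{duality} for $K=\Q_p$ is due to Bhatt and Lurie (\cite{Bhatt} \S6.5).

\medskip

We now fix notation and state the results that we quote. Tensor products, completions and quotients such as $M/p$ or $X/p$ are derived. If a complex $Z$ has finite total cohomology, then acyclicity of $Z_{\Q}$ identifies $\Det_{\Z_p}Z$ with $\prod_i|H^i(Z)|^{(-1)^{i+1}}\Z_p$. An object is \emph{built from} a list of objects if it has a finite filtration with these graded pieces. For a quasiregular semiperfectoid ring $R$, let $(\Prism_R,I)$ be its prism and $\cN^\bullet$ the Nygaard filtration, and put $\HT\{m\}=I^m/I^{m+1}$ and $\HT=\HT\{0\}$.

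Let $R_\infty$ be the $p$-completion of $\Z_p[p^{1/p^\infty}]$. Its prism $A$ is the $(p,u)$-completion of $\Z_p[u^{1/p^\infty}]$, with
$$\varphi(u)=u^p,\qquad\cN^iA=\xi^iA,\qquad I=\tilde\xi A,\qquad\text{where }\xi=u-p,\quad\tilde\xi=\varphi(\xi).$$
Fix a quasisyntomic cover of the completion of $X$ by a quasiregular semiperfectoid $R_\infty$-algebra $R^0$, with \v Cech nerve $R^\bullet$. We write $R\Gamma(-)$ for the totalization of the values on $R^\bullet$.

\smallskip
(A) (\cite{Bhatt} \S\S5.5, 6.1.) A perfect \emph{gauge} $G$ is a perfect complex on the stack $X^{\cN}$. It assigns to each quasiregular semiperfectoid $R$ over $X$ a perfect filtered module $\Fil^\bullet G(R)$ over $\cN^\bullet\Prism_R$, compatibly with base change. Let $G_1$ be the underlying module, and let $I^\bullet\otimes G_2$ be the base change along $\varphi:\cN^\bullet\Prism\to(I^i)_{i\in\Z}$. There are maps $\mathrm{can}:\Fil^iG\to G_1$ and $\varphi:\Fil^iG\to I^i\otimes G_2$. An $F$-gauge is a gauge $E$ with an isomorphism $E_1\simeq E_2$. We denote this module again by $E$, and
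$$R\Gamma_{\syn}(X,E)=\fib\big(\mathrm{can}-\varphi:R\Gamma(\Fil^0E)\to R\Gamma(E)\big).$$
One has $\Fil^i(\cO\{n\})=\cN^{i+n}\Prism\{n\}$.

\smallskip
(B) (\cite{BL} 5.4.2, 5.5.3, 5.5.8.) Let $\dR_R$ be the $p$-completed derived de Rham complex over $\Z_p$. Then $\dR_R\simeq\Prism_{R/p}$, and $\Prism_R\to\dR_R$ refines to a map of filtered rings $\gamma:\cN^\bullet\Prism_R\to F^\bullet\dR_R$. The fibre of $\gr^m\gamma:\gr^m_{\cN}\Prism_R\to L\Omega^m_R[-m]$ is functorially and $R$-linearly built from the complexes $(L\Omega_R^i/(m-i))[-i-1]$, $0\leq i<m$. Let $F^\bullet E_{\dR}$ be the base change of $\Fil^\bullet E$ along $\gamma$. By definition, $R\Gamma_{\dR}(X,E)=R\Gamma(E_{\dR})$.

\smallskip
(C) (\cite{BM} \S2, \cite{Bhatt} \S6.2.) There is a map of $F$-gauges $v_1:\cO/p\to\cO\{p-1\}/p$. Over $A$ it is $\xi^p$ times a generator of $A\{p-1\}$. On underlying modules it identifies $\Prism/p$ with $I\otimes\Prism\{p-1\}/p$.

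\smallskip
(D) (\cite{Bhatt} \S\S2.5, 2.6; \cite{BL2} \S\S3, 7, 8.) Let $\mathbb G_a^{\dR}$ be the quotient of $\mathbb G_a$ by the divided power hull of the origin. It is an algebra over $\mathbb G_a/p$. For a derived $\F_p$-scheme $Y$, the prismatization $Y^{\Prism}$ is the stack $B\mapsto Y(\mathbb G_a^{\dR}(B))$, and its Frobenius is induced by that of $Y$. For a smooth formal scheme $\mathfrak P$, the map $\mathfrak P\to(\mathfrak P/p)^{\Prism}$ is a flat cover. Finally, $\mathrm{Spf}(\dR_{R^\bullet})$ is the \v Cech nerve of a flat cover of $(X/p)^{\Prism}$.

\smallskip
The modules $\cN^i\Prism_{R^n}$ are discrete. The conjugate and Hodge filtrations show that the $F^i\dR_{R^n}$ lie in degrees $\geq-1$. So the complexes that we totalize are bounded below uniformly in $n$, and totalization commutes with the direct sums and filtered colimits that occur.

\begin{proof}
We begin with the first assertion. Put $D=R\Gamma_{\dR}(X,E)$.

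For a perfect gauge $G$, let $\cV^j=\cV^j(G)$ be the part of degree $j$ of $\gr^\bullet G(R)\otimes_{\gr^\bullet_{\cN}\Prism_R}R$. By flat descent the $\cV^j$ are perfect complexes on the completion of $X$, and almost all vanish. If $j$ is the lowest degree of $\gr^\bullet G$, then $\gr^jG=\cV^j$, so there is a canonical map $\cV^j\otimes\gr_{\cN}^{\bullet-j}\Prism\to\gr^\bullet G$. Repeating this with the cone, we find that
\begin{equation}\label{built}
\gr^\bullet G\ \text{ is built from the graded modules }\ \cV^j\otimes\gr_{\cN}^{\bullet-j}\Prism .
\end{equation}
Fix $h\geq1$ such that $\cV^j(E)=0$ for $j<-h$. Then $\Fil^{-h}E=E$. Since $I$ becomes $(p)$ over $\Prism_{R/p}$, the operator $p^h\varphi$ is defined on $E_{\dR}$, and $\varphi$ is defined on $D_{\Q}$.

\begin{lem}\label{graded}
The complexes $R\Gamma(\gr^mE)$ and $\gr^m_FD$ are perfect over $\Z_p$. The fibre of $\gamma:R\Gamma(E/\Fil^0)\to D/F^0$ has finite cohomology, and its determinant is $\Gamma(X,E)\cdot\Z_p$.
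\end{lem}
\begin{proof}
The complex $C_{ij}=R\Gamma(X,\cV^j\otimes L\Omega^i_{X/\Z_p})[-i]$ is perfect, because $X$ is proper and $L_{X/\Z_p}$ is perfect. By (\ref{built}) and flat descent for $L\Omega^i$, the complex $\gr_F^lD$ is built from the $C_{ij}$ with $i+j=l$. By (B), the fibre of $R\Gamma(\gr^mE)\to\gr_F^mD$ is built from the $(C_{ij}/(m-i-j))[-1]$ with $i+j<m$. Its cohomology is therefore finite, and its determinant is generated by $\prod_{l<m}(m-l)^{h_l}$. The product of these numbers over $m<0$ is $\Gamma(X,E)$.
\end{proof}

Let $\Lambda=\Z_p\tate$ be the $p$-completion of $\Z[t]$. Write $M\tate$ for the completion of $M\otimes\Z[t]$, taken $(p,I)$-adically for $\Prism_R$-modules and $p$-adically for de Rham complexes. We let $\varphi$ act trivially on $t$, and set
$$\cS(E):=\Tot\fib\big(\mathrm{can}-t\varphi:\Fil^0E(R^\bullet)\tate\longrightarrow E(R^\bullet)\tate\big).$$
This is a $p$-complete complex of $\Lambda$-modules, with
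\begin{equation}\label{fibres}
\cS(E)/(t-1)=R\Gamma_{\syn}(X,E),\qquad\cS(E)/t=R\Gamma(E/\Fil^0)[-1].
\end{equation}
We shall use the following remark twice. If $M$ is a $u$-complete complex of $\Z[u]$-modules and $\psi:M\to M$ is semilinear for $u\mapsto u^p$, then
\begin{equation}\label{contract}
1-u\psi\ \text{ is invertible on }M.
\end{equation}
Indeed, $u\psi$ preserves the $u$-adic filtration and is zero on its graded pieces.

\begin{lem}\label{perfect}
The complex $\cS(E)$ is perfect over $\Lambda$, and $\cS(E\{-k\})=0$ for $k>h$.
\end{lem}
\begin{proof}
For $k>h$ we have $\Fil^1(E\{-k\})=E\{-k\}$. So on each $R^n$ the map $\mathrm{can}$ is an isomorphism and $\varphi$ is divisible by $\tilde\xi$. As $\tilde\xi\equiv u^p$ modulo $p$, the second claim follows from (\ref{contract}).

For the first claim it is enough to show that $\cS(E)/p$ is perfect over $\F_p[t]$. Put $\overline E=\cone(v_1:E\{1-p\}/p\to E/p)$. By the second claim, $\cS(E)/p$ is built from finitely many complexes $\cS(\overline E\{-i(p-1)\})$. So it suffices to treat $\cS(\overline E)$, for arbitrary $E$.

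The values of $\overline E$ and $\Fil^0\overline E$ are killed by a power of $(p,I)$, so no completion is needed in forming $\cS(\overline E)$. By (C), the module underlying $\overline E$ is $(E/p)\otimes\HT$. The restriction of $\varphi$ to $\Fil^1\overline E$ factors through $I\otimes\overline E\to\overline E$. This map is null, because $I\otimes\HT\to\HT$ is zero. Thus $\mathrm{can}-t\varphi$ restricts to $\mathrm{can}$ on $\Fil^1$, and we get an exact triangle
$$R\Gamma(\overline E/\Fil^1)[-1]\otimes_{\F_p}\F_p[t]\longrightarrow\cS(\overline E)\longrightarrow R\Gamma(\gr^0\overline E)\otimes_{\F_p}\F_p[t].$$
The outer terms are perfect by Lemma \ref{graded}.
\end{proof}

To describe $\cS(E)_{\Q}$ we need an estimate from semilinear algebra. Let $P=\Z_p[u]$ and $P_k=P[u^{p^k}/p]\subset\Q_p[u]$. The elements $u^i/p^{\lfloor i/p^k\rfloor}$ form a $\Z_p$-basis of $P_k$, and $\varphi(P_k)\subset P_{k+1}\subset P_k$. Let $M$ be a $(p,u)$-complete complex of $P$-modules with a $\varphi$-semilinear endomorphism $\psi$. For a complex $B$ of $P$-modules with a semilinear endomorphism $\varphi$, put
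$$\mathcal C(B):=\fib\big(\xi^h-\psi\otimes\varphi\mid(M\otimes_PB)^\wedge_p\big).$$

\begin{lem}\label{estimate}
The cohomology of $\mathcal C(P_0/P)$ is killed by a power of $p$ which depends only on $p$ and $h$.
\end{lem}
\begin{proof}
We have $P/\xi=\Z_p$ and $P_k/\xi=\Z_p[z]/(pz-p^{p^k})$. Hence $(P_k/P)/\xi$ is a module killed by $p$, and the cohomology of $(M\otimes(P_k/P_{k+1}))/\xi^h$ is killed by $p^{2h}$. Since $\varphi=0$ on $P_k/P_{k+1}$, the same holds for $\mathcal C(P_k/P_{k+1})$. Put $N=H^i(\mathcal C(P_0/P))$. We conclude that
\begin{equation}\label{image}
p^{2h(k+1)}N\subset\mathrm{im}\big(H^i(\mathcal C(P_{k+1}/P))\to N\big).
\end{equation}

Set $m=2h(k+1)+1$, with $k$ so large that $p^k>mh$. We claim that the map $\mathcal C(P_{k+1}/P)\to\mathcal C(P_0/P)/p^m$ is null. Let $J'\subset J$ be the ideals of $P/p^m$ generated by $u^{p^{k+1}}$ and $u^{p^k}$. Let $P^+_{k+1}\subset P_{k+1}$ be the span of the basis elements of degree at least $p^{k+1}$. The map $P_{k+1}/P\to(P_0/P)/p^m$ is represented by the map of complexes
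$$[\,u^{p^{k+1}}P\to P^+_{k+1}\,]\longrightarrow[\,P/p^m\to P_0/p^m\,].$$
Both $P^+_{k+1}$ and $J$ map to zero in $P_0/p^m$, since $p^k>m$. So this map factors through $J'[1]\to J[1]$, compatibly with $\varphi$.

In $P/p^m$ the element $\xi$ is a non-zero-divisor, and it divides $u^m-p^m=u^m$. As $p^{k+1}-p^k>mh$, we get $\varphi(J)\subset J'\subset u\xi^hJ$. Therefore $\mathcal C(J')\to\mathcal C(J)$ factors through the fibre of
$$\xi^h-\psi\otimes\varphi:M\otimes J\longrightarrow M\otimes\xi^hJ.$$
The generators $u^{p^k}$ and $\xi^hu^{p^k}$ identify both sides with $M/p^m$. The map then has the form $1-u\psi'$ with $\psi'$ semilinear, so it is invertible by (\ref{contract}). This proves the claim.

The claim and (\ref{image}) give $p^{m-1}N\subset p^mN$. The module $p^{m-1}N$ is thus $p$-divisible and derived $p$-complete, hence zero.
\end{proof}

\begin{lem}\label{FMlem}
The map $\gamma$ induces an isomorphism
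$$\cS(E)_{\Q}\stackrel{\sim}{\longrightarrow}\fib\big(1-t\varphi:(F^0D)\tate_{\Q}\to D\tate_{\Q}\big).$$
\end{lem}
\begin{proof}
Call a map an \emph{isogeny} if the cohomology of its cone is killed by a power of $p$ depending only on $p$ and $h$. Let $R=R^n$ and $M=E(R)\tate$. It suffices to prove that
\begin{equation}\label{localmap}
(\gamma,p^h\gamma):\ \mathcal T:=\fib(\mathrm{can}-t\varphi:\Fil^0M\to M)\longrightarrow\fib\big(p^h-tp^h\varphi:F^0E_{\dR}(R)\tate\to E_{\dR}(R)\tate\big)
\end{equation}
is an isogeny. Indeed, the uniform lower bound then shows that each cohomology group of the totalized cone is killed by a power of $p$.

Regard $R$ as an $R_\infty$-algebra, and let $A_{\cris}=\dR_{R_\infty}$. The filtered map
$$\cN^\bullet\Prism_R\,\widehat\otimes_{\xi^\bullet A}\,F^\bullet A_{\cris}\longrightarrow F^\bullet\dR_R$$
is an isomorphism. On underlying complexes this is the K\"unneth formula for $R/p=R\otimes_{R_\infty}R_\infty/p$. On graded pieces it can be checked after base change along $\gr^\bullet A_{\cris}\to R_\infty$, where both sides become $\gr^\bullet\dR_{R/R_\infty}$ (\cite{BL} \S5.2).

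Let $A_{\max}=A[\xi/p]^\wedge_p=(A\otimes_PP_0)^\wedge_p$, filtered by the powers of $\xi/p$. There is a filtered map $A_{\cris}\to A_{\max}$, and $\tilde\xi/p$ is a unit of $A_{\cris}$. Put $\psi=\tilde\xi^ht\varphi$, an endomorphism of $M=\Fil^{-h}M$. For $B=A_{\cris}$ or $A_{\max}$, let $M_B$ be the completed filtered tensor product of $M$ and $B$, and put
$$\mathcal T_B=\fib(p^h-\Phi:F^0M_B\to M_B),\qquad\Phi=(p/\tilde\xi)^h(\psi\otimes\varphi).$$
Then (\ref{localmap}) is the map $\mathcal T\to\mathcal T_{A_{\cris}}$. The map $\gr^iA\to\gr^iB$ is injective, with cokernel killed by $p^i$. Only the degrees $i<h$ contribute to $M_B/F^0$, so
\begin{equation}\label{isog}
M/\Fil^0\longrightarrow M_B/F^0\quad\text{is an isogeny.}
\end{equation}

The Frobenius maps of $A_{\cris}$ and $A_{\max}$ both factor through one map $A_{\max}\to A_{\cris}$, since $\varphi(\xi/p)=\tilde\xi/p$. So $\Phi$ is null on the cone of $M_{A_{\cris}}\to M_{A_{\max}}$. Now $\mathcal T_B$ is the fibre of $\fib(p^h-\Phi\mid M_B)\to M_B/F^0$. By (\ref{isog}), it follows that $\mathcal T_{A_{\cris}}\to\mathcal T_{A_{\max}}$ is an isogeny.

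It remains to treat the right vertical map of the commutative square
$$\begin{array}{ccc}
\mathcal C(P)&\xrightarrow{\ (\xi^h,\,1)\ }&\mathcal T\\
\downarrow&&\downarrow\\
\mathcal C(P_0)&\xrightarrow{\ (\xi^h,\,p^h)\ }&\mathcal T_{A_{\max}}.
\end{array}$$
The left vertical map is an isogeny by Lemma \ref{estimate}. Up to the term $M_{A_{\max}}/p^h$, the map between the horizontal cones is
$$\fib(M/\xi^h\to M/\Fil^0)\longrightarrow\fib(M_{A_{\max}}/\xi^h\to M_{A_{\max}}/F^0).$$
This is an isogeny by (\ref{isog}), and because $(P_0/P)/\xi$ is killed by $p$.
\end{proof}

\begin{lem}\label{rigid}
There is a perfect complex $H$ over $\Q_p$ with an endomorphism $\varphi$ such that
$$\fib(1-t\varphi\mid D\tate_{\Q})\simeq\fib(1-t\varphi\mid H\otimes\Lambda_{\Q}),\qquad L(X,E,t)=\prod_i\Det(1-t\varphi\mid H^i(H))^{(-1)^{i+1}}.$$
\end{lem}
\begin{proof}
Cover $X$ by finitely many affine opens $U_\alpha$, and embed each of them as a closed subscheme of an affine space. Let $U^n$ be the disjoint union of the $U_{\alpha_0}\cap\dots\cap U_{\alpha_n}$. Let $\mathfrak P^n$ be the $p$-completed disjoint union of the corresponding products of affine spaces, with the Frobenius lift which raises the coordinates to the $p$-th power. Put
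$$\mathrm{Spf}(\cD^n)=(U^n/p)^{\Prism}\times_{(\mathfrak P^n/p)^{\Prism}}\mathfrak P^n.$$
By (D), $\cD^n$ is the completed derived divided power envelope of $U^n$, and $\mathrm{Spf}(\cD^\bullet)$ is the \v Cech nerve of a flat cover of $(X/p)^{\Prism}$. Thus $D=\Tot E(\cD^\bullet)$. The terms are uniformly bounded below, as $\cD^0$ is bounded and $\cD^n$ is $p$-completely flat over it.

Let $B_k^n$ be the affinoid algebra of the closed tube defined by $|f|^{p^k}\leq|p|$, for $f$ in the ideal of $U^n$. Frobenius induces maps $B^n_k\to B^n_{k+1}$. Let $B^\circ\subset B^n_0$ be the ring of power-bounded elements. The ideal of $U^n$ maps into $pB^\circ$, so $U^n/p$ has a point with values in $B^\circ/p$, and hence in $\mathbb G_a^{\dR}(B^\circ)$. This defines a map $\cD^n\to B_0^n$ which is functorial in the pair $(U^n/p,\mathfrak P^n)$. In particular it is cosimplicial and commutes with Frobenius. Put $M_0^n=E(\cD^n)\otimes_{\cD^n}B_0^n$, and write $M_0^n\tate$ for its base change to the Tate algebra $B_0^n\tate$.

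We first show that $\varphi$ is nilpotent on each cohomology group of the cones of
\begin{equation}\label{tubemap}
D_{\Q}\longrightarrow\Tot M_0^\bullet\qquad\text{and}\qquad D\tate_{\Q}\longrightarrow\Tot M_0^\bullet\tate .
\end{equation}
By the lower bound and Mayer--Vietoris, we may fix $n$ and work locally on $\mathfrak P^n$. We drop $n$, and assume that $U$ is cut out by a regular sequence $f=(f_1,\dots,f_c)$. Let $Y'\subset\mathfrak P/p$ be the derived zero locus of the $f_i^p$, which is the Frobenius pullback of $U/p$. Let $\cD'$ be its envelope. The Frobenius of the pair $(U/p,\mathfrak P)$ factors through $(Y',\mathfrak P)$. So the Frobenius of the arrow $\cD_{\Q}\to B_0$ factors through the restriction map
$$(\cD'_{\Q}\to B_1)\longrightarrow(\cD_{\Q}\to B_0).$$
The four rings $\cD'_{\Q},B_1,\cD_{\Q},B_0$ are obtained from the chain
$$\Z_p[y,\,y^{pi}/i!\ (i\geq1)]\ \subset\ \Z_p[y,\,y^p/p]\ \subset\ \Z_p[y^i/i!\ (i\geq1)]\ \subset\ \Z_p[y/p],\qquad y=(y_1,\dots,y_c),$$
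by base change along $y\mapsto f$, completion, and inversion of $p$. The middle inclusion gives a diagonal $B_1\to\cD_{\Q}$ in this square of rings. Hence Frobenius is null, as a semilinear map, on the cone of $\cD_{\Q}\to B_0$. This remains so after tensoring with $E(\cD)$. The same argument applies with the variable $t$ adjoined, which proves the claim. In particular, the second map in (\ref{tubemap}) is an isomorphism on $\fib(1-t\varphi)$.

Next let $M_k^n$ be the base change of $M_0^n$ along $\varphi^k:B_0^n\to B_k^n$. The linearized Frobenius of $E(\cD^n)$ is an isomorphism after inverting $p$. It therefore gives isomorphisms $M^n_{k+1}\otimes_{B^n_{k+1}}B^n_k\simeq M^n_k$. The $M^n_k$ glue to perfect complexes $\mathcal M$ on the open tubes $]U^n[$, compatible with simplicial pullback, and $\varphi^*\mathcal M\simeq\mathcal M$. The restriction $M^n_{k+1}\to M^n_k$ and the Frobenius pullback $M^n_k\to M^n_{k+1}$ compose to $\varphi$ in both orders. So restriction is an isomorphism on $\fib(1-t\varphi)$, and
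$$\fib(1-t\varphi\mid D\tate_{\Q})\simeq\fib\big(1-t\varphi\mid\Tot R\varprojlim_kM_k^\bullet\tate\big).$$

Define $H=\Tot R\Gamma(]U^\bullet[,\mathcal M)$. The face maps between the tubes are flat, and so is $\varphi$. Thus each cohomology sheaf $\mathcal E$ of $\mathcal M$ is a convergent $F$-isocrystal on $X_{\F_p}$. It is overconvergent because $X$ is proper. The \v Cech--Alexander complex $\Gamma(]U^\bullet[,\mathcal E)$ computes its convergent cohomology \cite{Ogus}, which here is its rigid cohomology. This cohomology has finite total dimension \cite{Kedlaya}, and the alternating product of the polynomials $\Det(1-t\varphi)$ on it is the $L$-function of $\mathcal E$ \cite{ELS}. The fibre of $\mathcal M$ at the Teichm\"uller lift of a closed point $x$ is $E_x[1/p]$. So $H$ is perfect, and it computes $L(X,E,t)$.

It remains to see that $H\otimes\Lambda_{\Q}\to\Tot R\varprojlim M_k^\bullet\tate$ is an isomorphism. We may replace $\mathcal M$ by a single sheaf $\mathcal E$. The tubes are quasi-Stein, so the target is the complex of null sequences in the complex of Fr\'echet spaces $\Gamma(]U^\bullet[,\mathcal E)$. The latter has finite-dimensional cohomology, so it is strict by the open mapping theorem. Taking null sequences is exact on strict complexes of Fr\'echet spaces, and the result follows.
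\end{proof}

Two choices of cover and embeddings give the same $H$, as one sees by comparing both with their union. Lemmas \ref{FMlem} and \ref{rigid} give an exact triangle of perfect $\Lambda_{\Q}$-complexes
\begin{equation}\label{family}
(D/F^0)\otimes\Lambda_{\Q}[-1]\longrightarrow\cS(E)_{\Q}\longrightarrow\fib(1-t\varphi\mid H\otimes\Lambda_{\Q}).
\end{equation}
Its fibre at $t=1$ is the triangle (\ref{triangle}). The perfectness claims of the Theorem follow from Lemmas \ref{graded} and \ref{perfect}.

Trivialize the determinant of the last term of (\ref{family}) by the identity of $H$. This gives
$$\vartheta:\Lambda_{\Q}\stackrel{\sim}{\longrightarrow}\mathcal L_{\Q},\qquad\mathcal L:=\Det_\Lambda\cS(E)\otimes_{\Z_p}\Det_{\Z_p}(D/F^0).$$
The line $\mathcal L$ is free, since $\mathrm{Pic}(\Lambda)=\mathrm{Pic}(\F_p[t])=0$. Since $p$ is a prime element of $\Lambda$, we have $\Lambda_{\Q}^\times=p^{\Z}\Lambda^\times$. So $\mathcal L=\vartheta(p^a)\Lambda$ for some integer $a$.

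We compute $a$ at $t=0$. There the last term of (\ref{family}) is the fibre of the identity, so the chosen trivialization is the one given by acyclicity. By (\ref{fibres}), the first map is the inverse of $\gamma_{\Q}[-1]$. Hence $\mathcal L/t$ is the inverse of the determinant computed in Lemma \ref{graded}, and $p^a\Z_p=\Gamma(X,E)^{-1}\Z_p$. Specializing at $t=1$, we obtain
\begin{equation}\label{theta}
\Delta(X,E)=\vartheta\big(\Gamma(X,E)^{-1}\big)\cdot\Z_p.
\end{equation}
The trivializations $\vartheta$ and $\lambda$ differ only on $H''$. By Lemma \ref{rigid},
$$\vartheta(1)=\pm\lambda\Big(\prod_i\Det(1-\varphi\mid H^i(H''))^{(-1)^i}\Big)=\pm\lambda\big(L^*(X,E)^{-1}\big).$$
This proves the first assertion.

\bigskip

We turn to the second assertion. From now on $X=\mathrm{Spec}(\cO_K)$, which we omit from the notation. Let $k$ be the residue field, $\pi$ a uniformizer, and $e$ the derivative at $\pi$ of its Eisenstein polynomial, so that $e$ generates the different. We quote three more results.

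\smallskip
(E) (\cite{BL2} \S9, \cite{AHLB} \S2.) Perfect crystals of $\HT$-modules are equivalent to complexes of $\cO_K[\Theta]$-modules which are perfect over $\cO_K$, and on whose cohomology modulo $\pi$ the operator $\Theta^p-e^{p-1}\Theta$ is nilpotent. Here $R\Gamma$ is the fibre of $\Theta$, tensor products follow the Leibniz rule, and $\HT\{m\}$ corresponds to $(\cO_K,me)$. Consequently $H^0(\HT)=\cO_K$, the module $\omega:=H^1(\HT)$ is free of rank one, and for any such crystal $N$ the cup product
$$R\Gamma(N)\otimes_{\cO_K}R\Gamma(N^\vee)\longrightarrow\omega[-1]$$
is perfect.

\smallskip
(F) (\cite{BM} \S4 and Theorem 1.8.) The ring $\cO_K$ is $F$-smooth. In particular each $R\Gamma(\HT\{m\})$ is Nygaard complete, and the fibre of $\varphi:R\Gamma(\gr^m_{\cN}\Prism)\to R\Gamma(\HT\{m\})$ lies in degrees $\geq m+2$. Moreover $R\Gamma_{\syn}(\cO\{n\})\simeq R\Gamma(K,\Z_p(n))$ for $n\geq2$.

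\smallskip
(G) (\cite{BS}.) Perfect $F$-crystals over $\Prism[1/I]^\wedge_p$ are equivalent to lisse $\Z_p$-complexes on $\mathrm{Spec}(K)$. So $E$ has an \'etale realization $T(E)$, and there is a multiplicative map $R\Gamma_{\syn}(E)\to R\Gamma(K,T(E))$. Every lattice in a crystalline representation is the realization of a prismatic $F$-crystal in vector bundles. By \cite{GL} (see also \cite{Pentland}), this crystal underlies a perfect $F$-gauge.

\smallskip
For $i\geq1$ we have $L\Omega^i_{\cO_K}[-i]\simeq(\cO_K/e)[-1]$. By (B) and (E), the fibre in (F) therefore lies in degrees $\leq2$. It follows that
\begin{equation}\label{segal}
\varphi:R\Gamma(\gr^m_{\cN}\Prism)\stackrel{\sim}{\longrightarrow}R\Gamma(\HT\{m\})\qquad\text{for }m\geq1.
\end{equation}

\begin{lem}\label{segallem}
If $G$ is a perfect gauge with $\cV^j(G)=0$ for $j\geq l$, then $\varphi:R\Gamma(\Fil^lG)\to R\Gamma(I^l\otimes G_2)$ is an isomorphism.
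\end{lem}
\begin{proof}
Filter the source by $\Fil^\bullet$ and the target by the powers of $I$. By (\ref{built}) and (\ref{segal}), $\varphi$ is an isomorphism on graded pieces. The target is complete, so we must show that $R\varprojlim_iR\Gamma(\Fil^iG)=0$.

Choose $a$ with $\Fil^aG=G_1$. On each $R^n$ the maps $\cN^{i-a}\Prism\otimes G_1\to\Fil^iG$ form a pro-isomorphism, as one checks on free filtered modules with generators in degrees $\geq a$. So it suffices to show that the exact functor $N\mapsto R\varprojlim R\Gamma(\cN^i\Prism\otimes N)$ vanishes on $G_1$. By $(p,I)$-completeness we may replace $G_1$ by the crystals $G_1\otimes\HT\{m\}/p$. By (E), these are built from shifts of the crystals $\HT\{m'\}/\pi$. On those the functor vanishes by (F).
\end{proof}

Put $E^*=E^\vee\{1\}$, and let $Q(E)$ be the cone of $R\Gamma_{\syn}(E)\to R\Gamma(K,T(E))$. The complex $R\Gamma_{\syn}(\cO\{1\})=(\cO_K^\times)^\wedge_p[-1]$ is concentrated in degree $1$. So the invariant map of local class field theory factors through $Q(\cO\{1\})\to\Z_p[-2]$, and we obtain a pairing
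\begin{equation}\label{pairing}
Q(E)\otimes R\Gamma_{\syn}(E^*)\longrightarrow\Z_p[-2].
\end{equation}
By (C), inverting $v_1$ turns both $\Fil^0E/p$ and $E/p$ into $(E/p)[1/I]$. Hence (G) gives
$$Q(E)/p=R\Gamma_{\syn}\big(\cone(E/p\to(E/p)[1/v_1])\big).$$
Let $\Xi$ be this cone for $E=\cO\{1\}$, and let $\tau:R\Gamma_{\syn}(\Xi)\to\F_p[-2]$ be the invariant map. The module underlying $\Xi$ contains $(I^{-1}\Prism\{1\}/\Prism\{1\})/p\simeq\HT/p$. Using the boundary map $H^1(\Xi)\to H^2_{\syn}(\Xi)$, we get from $\tau$ a linear form
$$\tau_0:\omega/p=H^1(\HT/p)\longrightarrow\F_p.$$

\begin{lem}\label{socle}
The pairing $\cO_K/p\times\omega/p\to\F_p$, $(a,x)\mapsto\tau_0(ax)$, is perfect.
\end{lem}
\begin{proof}
Let $G=\cone(v_1:\cO\{1\}/p\to\cO\{p\}/p)$. It maps to $\Xi$, and its underlying module is $\HT/p$. By Lemma \ref{segallem}, $\varphi:R\Gamma(\Fil^0G)\to R\Gamma(G)$ is an isomorphism. So $H^2_{\syn}(G)$ is the cokernel of $1-\psi$ on $\omega/p$, where $\psi=\mathrm{can}\circ\varphi^{-1}$. By (F), the group $H^2_{\syn}(\cO\{p\}/p)$ maps onto $H^2(K,\mu_p)$, so $\tau$ is non-zero on $H^2_{\syn}(G)$. We have shown that $\tau_0\neq0$ and $\tau_0\psi=\tau_0$.

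The rings $R=R^n$ are $p$-torsion free, hence so are $\HT_R$ and $\gr^i_{\cN}\Prism_R$. Thus $\Fil^0G(R)$ is an ordinary module, isomorphic to $\cN^p/(p\cN^p+\xi^p\cN^1)$. It is killed by $(p,\xi^p)=(p,I)$. So it is functorially a module over the $\cO_K$-algebra $\HT_R/p$. For this structure $\mathrm{can}$ is linear, while $\varphi(ay)=a^p\varphi(y)$. Therefore
$$\psi(a^px)=a\,\psi(x)\qquad(a\in\cO_K,\ x\in\omega/p).$$
Choose $x$ with $\tau_0(x)\neq0$. For large $i$ we have $\pi\psi^i(x)=\psi^i(\pi^{p^i}x)=0$, and $\tau_0(\psi^ix)\neq0$. So $\tau_0$ is non-zero on the socle of $\omega/p$. This socle is simple, so $\ker\tau_0$ contains no non-zero $\cO_K$-submodule, which proves the lemma.
\end{proof}

\begin{lem}\label{duality}
The pairing (\ref{pairing}) is perfect. Hence there is an exact triangle
$$R\Gamma_{\syn}(E)\longrightarrow R\Gamma(K,T(E))\longrightarrow R\Gamma_{\syn}(E^*)^\vee[-2].$$
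\end{lem}
\begin{proof}
Both complexes in (\ref{pairing}) are perfect, so we may work modulo $p$. Call a gauge $G$ \emph{torsion} if it is a perfect complex of $\cO/p$-modules with $G[1/v_1]=0$. Then $G^D:=\mathcal Hom_{\cO/p}(G,\Xi)=\mathcal Hom_{\cO/p}(G,\cO\{1\}/p)[1]$ is again torsion.

The complex $Q(E)/p$ is the colimit over $i$ of $R\Gamma_{\syn}(G)$, for $G=\cone(v_1^i:E/p\to E\{i(p-1)\}/p)$. For this $G$ we have $G^D=\cone(v_1^i:E^*\{-i(p-1)\}/p\to E^*/p)$. By Lemma \ref{perfect}, $R\Gamma_{\syn}(G^D)=R\Gamma_{\syn}(E^*)/p$ for large $i$. So it is enough to prove that
\begin{equation}\label{torsionpairing}
R\Gamma_{\syn}(G)\otimes_{\F_p}R\Gamma_{\syn}(G^D)\longrightarrow R\Gamma_{\syn}(\Xi)\stackrel{\tau}{\longrightarrow}\F_p[-2]
\end{equation}
is perfect. By d\'evissage we may take $i=1$.

For any gauge $G$, put $\sA(G)=R\Gamma(\Fil^0G)$, $\sB_1(G)=R\Gamma(G_1)$ and $\sB_2(G)=R\Gamma(G_2)$. Let $\sA_1$, $\sA_2$ and $\sA_{12}$ be the fibres of the maps from $\sA$ to $\sB_1$, $\sB_2$ and $\sB_1\oplus\sB_2$. The stack $X^{\cN}$ contains two disjoint open copies of $X^{\Prism}$. These three functors are cohomology with supports in the complement of the first, of the second, and of their union. Cup product and the map $\sA_{12}(\Xi)\to R\Gamma_{\syn}(\Xi)$ give a pairing
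\begin{equation}\label{halfpairing}
\sA_1(G)\otimes_{\F_p}\sA_2(G^D)\longrightarrow\sA_{12}(\Xi)\longrightarrow\F_p[-2].
\end{equation}
We claim that (\ref{halfpairing}) is perfect for every torsion gauge $G$.

Let $G(l)$ be the gauge with $\Fil^iG(l)=\Fil^{i+l}G$, and let $s:G(1)\to G$ be the natural map. For large $l$ we have $\sA_1(G(-l))=0$, and also $\sA_2(G(-l)^D)=\sA_2(G^D(l))=0$ by Lemma \ref{segallem}. The cone of $s^l:G\to G(-l)$ is built from the cones $G(-i)/s$. These are associated graded modules, and we filter them as in (\ref{built}), now over $\gr^\bullet_{\cN}\Prism/p$. This reduces the claim to gauges of the form
$$\Fil^iG=W\otimes_{\cO_K}\gr_{\cN}^{i+m}\Prism,\qquad s=0,$$
where $m\in\Z$ and $W$ is a perfect complex over $\cO_K/p$. Here $G_1=0$ and $G_2=W\otimes\HT\{m\}$. The dual $G^D$ has the same form, with $W$ replaced by its $\cO_K/p$-dual $W^\vee$ and $m$ by $-m$. Thus
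$$\sA_1(G)=W\otimes R\Gamma(\gr^m_{\cN}\Prism),\qquad\sA_2(G^D)=W^\vee\otimes\fib\big(\varphi:R\Gamma(\gr_{\cN}^{-m}\Prism)\to R\Gamma(\HT\{-m\})\big).$$
The evaluation $G\otimes G^D\to\Xi$ is multiplication of graded modules, with values in the gauge $\Xi_0=\cone(s:\cO\{1\}\to\cO\{1\}(-1))/p$. We have
$$\sA_{12}(\Xi_0)=\fib\big(\cO_K\to R\Gamma(\HT)\big)/p=(\omega/p)[-2],$$
and $\tau$ restricts to $\pm\tau_0$ on it, by the definition of $\tau_0$. There are three cases.
\begin{itemize}
\item If $m<0$, both sides vanish, the second by (\ref{segal}).
\item If $m=0$, we are pairing $W$ with $W^\vee\otimes\omega[-2]$. This is perfect by Lemma \ref{socle}.
\item If $m>0$, then by (\ref{segal}) we are pairing $W\otimes R\Gamma(\HT\{m\})$ with $W^\vee\otimes R\Gamma(\HT\{-m\})[-1]$ by cup product. This is perfect by (E) and Lemma \ref{socle}.
\end{itemize}
This proves the claim.

Now take for $G$ the $F$-gauge $\cone(v_1:E/p\to E\{p-1\}/p)$, and write $\sB$ for $\sB_1\simeq\sB_2$. The modules underlying $G$ and $G^D$ are dual crystals over $\HT/p$. By (E) and Lemma \ref{socle}, the pairing $\sB(G)\otimes\sB(G^D)\to\F_p[-1]$ is perfect. The rest is the usual gluing argument for Poincar\'e--Lefschetz duality. Cup product maps the first of the triangles
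$$\sB(G)[-1]\to\sA_{12}(G)\to\sA_1(G),\qquad\sA_2(G^D)\to\sA(G^D)\to\sB(G^D)$$
to the shifted dual of the second. So $\sA_{12}(G)$ and $\sA(G^D)$ are in perfect duality. Applying the same reasoning to the triangles
$$\sA_{12}(G)\to R\Gamma_{\syn}(G)\to\sB(G),\qquad\sB(G^D)[-1]\to R\Gamma_{\syn}(G^D)\to\sA(G^D),$$
we find that (\ref{torsionpairing}) is perfect.
\end{proof}

Using (G), choose a perfect $F$-gauge $E$ with $T(E)=T$ whose underlying crystal is a vector bundle. The next lemma holds for any such $E$, so it also applies to $E^*$ and $V^*$.

\begin{lem}\label{BKlem}
There are natural isomorphisms $\cV^j_{\Q}\simeq\gr^jD_{\dR}(V)$, $(D/F^0)_{\Q}\simeq D_{\dR}(V)/F^0$ and $H\simeq D_{\cris}(V)$. They identify (\ref{triangle}) with the corresponding triangle for $C_f(V)$. They identify the maps $H^i_{\syn}(E)_{\Q}\to H^i(K,V)$ with those of Bloch and Kato. Moreover $\bigotimes_j\Det_{\cO_K}\cV^j=\Det_{\cO_K}M_T$.
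\end{lem}
\begin{proof}
We evaluate on $\cO_C$. Let $\xi$ now generate $\cN^1A_{\inf}$, and let $\mu=[\epsilon]-1$. By \cite{BMS} Lemma 4.26, $E(\cO_C)[1/\mu]=T\otimes A_{\inf}[1/\mu]$. By (A), the base change of $\Fil^\bullet E(\cO_C)$ to $(\xi^iA_{\inf})_{i\in\Z}$ is $\xi^\bullet\varphi^{-1}(E(\cO_C))$. After inverting $\varphi^{-1}(\mu)$, which is a unit of $B_{\dR}^+$, this becomes $T\otimes\xi^\bullet A_{\inf}[1/\varphi^{-1}(\mu)]$. We obtain $G_K$-equivariant isomorphisms
$$E_{\dR}(\cO_C)\otimes B_{\cris}\simeq V\otimes B_{\cris},\qquad E_{\dR}(\cO_C)\otimes B_{\dR}\simeq V\otimes B_{\dR},$$
the first compatible with $\varphi$ and the second filtered.

Since $L\Omega^i_{\cO_K}$ is torsion for $i>0$, we have $(\gr^j_FD)_{\Q}=\cV^j_{\Q}$. The resulting graded map
\begin{equation}\label{HTmap}
\bigoplus_j\cV^j_{\Q}\otimes_K\gr^{\bullet-j}B^+_{\dR}\longrightarrow\gr^\bullet E_{\dR}(\cO_C)_{\Q}
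\end{equation}
is the identity modulo $\xi$, hence an isomorphism. Inverting $\xi$ gives $\bigoplus_j\cV^j_{\Q}\otimes C(m-j)\simeq V\otimes C(m)$. So the $\cV^j_{\Q}$ lie in degree $0$, and taking invariants gives $\cV^j_{\Q}\simeq\gr^jD_{\dR}(V)$. It follows that $(D/F^0)_{\Q}$ maps isomorphically to $(V\otimes B_{\dR}/B^+_{\dR})^{G_K}=D_{\dR}(V)/F^0$.

The reduced special fibre is a point, so $H=E(k)_{\Q}$, a space on which $\varphi$ is bijective. Since $\varphi$ is nilpotent on each cohomology group of the cone of (\ref{tubemap}), the map $H\to\Tot M_0^\bullet$ lifts uniquely to a $\varphi$-equivariant map $H\to D_{\Q}$. This lift is a section of $D_{\Q}\to E(k)_{\Q}$. Specializing along $\cO_C\to\overline k$, we see that $H\to E_{\dR}(\cO_C)_{\Q}\subset V\otimes B_{\cris}$ is injective. Comparing dimensions gives $H\simeq D_{\cris}(V)$. By the construction of (\ref{triangle}), we now have
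$$R\Gamma_{\syn}(E)_{\Q}\simeq\fib\big(H\to H\oplus(D/F^0)_{\Q}\big)\simeq C_f(V).$$
Evaluation on $\cO_C$ maps this complex in the standard way to the homotopy invariants of
$$V\otimes\fib\big(B_{\cris}\to B_{\cris}\oplus B_{\dR}/B^+_{\dR}\big)\simeq V,$$
and that is the definition of the Bloch--Kato maps.

We must check that this map from $R\Gamma_{\syn}(\cO_C,E)$ to $V$ is the \'etale realization. Both factor equivariantly through
$$T\otimes\fib\big(1-\varphi:A_{\inf}[1/\varphi^{-1}(\mu)]\to A_{\inf}[1/\mu]\big).$$
The fibre here is the colimit over $n$ of the complexes $R\Gamma_{\syn}(\cO_C,\cO\{n\})(-n)=\Z_p$. So this complex is $T$, and the two maps agree. No question of continuity arises, because continuous $H^0$ and $H^1$ inject into the cohomology of the abstract group $G_K$.

Finally, $\Det\,E$ is an invertible $F$-gauge with realization $\Det\,T$, and $\cV^w(\Det\,E)=\bigotimes_j\Det\,\cV^j$. The determinant of (\ref{HTmap}) is the corresponding map for $\Det\,E$, since both are the identity modulo $\xi$. Over $\cO_C$ we have $\Det\,E\simeq\cO\{-w\}$, because \'etale $\varphi$-modules over $A_{\inf}$ are trivial. Its underlying module is then $\Det\,T\otimes\mu^wA_{\inf}$. As $\mu\equiv\mathbf t$ modulo $F^2B_{\dR}$, the lattice $\bigotimes_j\Det\,\cV^j$ satisfies (\ref{lattice}).
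\end{proof}

We can now conclude. By Lemmas \ref{duality} and \ref{BKlem},
\begin{equation}\label{product}
\Delta(E)\otimes\Delta(E^*)^{-1}=\Det_{\Z_p}R\Gamma(K,T)\otimes\Det_{\Z_p}(D/F^0)\otimes\Det_{\Z_p}^{-1}(D^*/F^0),
\end{equation}
where $D^*=R\Gamma_{\dR}(E^*)$. The two trivializations $\vartheta$ induce $\pm\delta$ on this line. By (\ref{theta}), it is therefore generated by the image under $\delta$ of
$$\Gamma(E)^{-1}\,\Gamma(E^*)=\prod_{j<0}(-j-1)!^{-[K:\Q_p]r_j}\prod_{j\geq0}j!^{\,[K:\Q_p]r_j}=\pm\prod_j\Gamma^*(-j)^{-[K:\Q_p]r_j}.$$

It remains to identify the two de Rham factors. For each $j<0$, the complex $D/F^0$ has one graded piece $\cV^j$ and $-j-1$ pieces $(\cV^j/e)[-1]$. Each of the latter has determinant $d_K^{r_j}\Z_p$. Hence
$$\Det_{\Z_p}(D/F^0)=\bigotimes_{j<0}d_K^{-(j+1)r_j}\,\Det_{\Z_p}\cV^j.$$
The complex $\cV^{-1-j}(E^*)$ is the $\cO_K$-dual of $\cV^j$, so its $\Z_p$-dual for the trace form is $e^{-1}\cV^j$. The same computation for $E^*$ thus gives
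$$\Det^{-1}_{\Z_p}(D^*/F^0)=\bigotimes_{j\geq0}d_K^{-jr_j}\,\Det_{\Z_p}(e^{-1}\cV^j)=\bigotimes_{j\geq0}d_K^{-(j+1)r_j}\,\Det_{\Z_p}\cV^j.$$
By Lemma \ref{BKlem}, the product of these two lines is $d_K^{-(r+w)}\Det_{\Z_p}M_T$. Substituting in (\ref{product}) gives the second assertion.
\end{proof}

\end{document}
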